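\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\N}{\mathbf{Z}_{\geq 0}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tto}{\dashrightarrow}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hbir}{h_{\mathrm{bir}}}
\DeclareMathOperator{\st}{st}

\title{The possible entropies of complex rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

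\begin{abstract}
We determine which numbers are topological entropies of rational self-maps of complex projective space. Every non-negative real number is the entropy of a plane polynomial map. Every number larger than $\log 6$ is the entropy of a rational map of $\bP^3$ on all birational models at once. For maps with rational coefficients, the entropies are exactly the non-negative $\Sigma_2$ numbers of computability theory, and birational maps of a single projective space realize all of them. In particular the entropy can be uncomputable, and it is undecidable whether it is positive, although dynamical degrees are computable. Uncomputability persists when one takes the supremum of the entropy over all birational models.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $f:\bP^n\tto\bP^n$ be a dominant rational self-map of complex projective space, with dynamical degrees $\lambda_0(f),\dots,\lambda_n(f)$. A \emph{model} will mean a smooth projective variety $X$ with a birational map to $\bP^n$, through which $f$ acts on $X$. Let $\Gamma_X\subset X^{\N}$ be the closure of the set of orbits that never meet the indeterminacy set. The \emph{topological entropy} $\htop(f,X)$ is the entropy of the shift on $\Gamma_X$. Equivalently, it is the growth rate of separated sets of such orbits \cite{Fri07,Gue05}. We put
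$$
\htop(f):=\htop(f,\bP^n),\qquad \hbir(f):=\sup_X\htop(f,X).
$$
Dinh and Sibony \cite{DS05} proved that
\begin{equation}
\label{eqn:ds}
\htop(f)\leq\hbir(f)\leq\log\max_p\lambda_p(f).
\end{equation}
Equality holds throughout for holomorphic maps \cite{Gro03,Yom87}.

The right side of \eqref{eqn:ds} is a rigid quantity. It takes only countably many values \cite{BF00,Ure18}, and for maps over $\Q$ there is an algorithm that computes it to any precision \cite{Xie24}. The entropy has appeared to be rigid too. Diller and Roeder \cite{DR25}, who make this point, showed recently that $e^{\htop(f)}$ can be transcendental, by proving equality in \eqref{eqn:ds} for examples from \cite{BDJ20}. This raises the question of which numbers are entropies of rational maps. We answer it here, for complex and for rational coefficients. Over $\C$ there is no restriction at all.

\begin{thm}
\label{thm:punchline}
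\leavevmode
\begin{enumerate}
\item Let $d\geq2$ and $0\leq h\leq\log d$. There is $c\in[0,2]$ such that the polynomial map
$$
g_c(x,w)=(x^d,\ w+x-c)
$$
has entropy $h$ on $\bP^2$.
\item Let $h>\log 6$. There are $c\in[0,1)$ and an integer $m\geq3$ such that
$$
f_{c,m}(x,w,z)=\Bigl(x^2,\ w+x-c,\ z^m+\frac{1}{wz^m}\Bigr)
$$
satisfies $\htop(f_{c,m},X)=h$ for every model $X$.
\end{enumerate}
\end{thm}

Only countably many maps have rational coefficients, so these need a different answer. A real number $h$ is called a \emph{$\Sigma_2$ number} \cite{ZW01} if
$$
h=\sup_i\inf_j\, r(i,j)
$$
for some computable function $r:\N^2\to\Q$. This class contains the computable numbers, the limits of computable sequences of rationals, such as Chaitin's halting probability, and further numbers that are not such limits. It is stable under adding a computable number and under multiplying by a positive computable number. Our main result is the following.

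\begin{thm}
\label{thm:main}
There is an integer $k$ such that the following are equivalent for every real number $h\geq0$.
\begin{enumerate}
\item $h=\htop(f)$ for a dominant rational self-map $f$ of some $\bP^n$ with algebraic coefficients.
\item $h$ is a $\Sigma_2$ number.
\item $h=\htop(f)$ for a birational self-map $f$ of $\bP^k$ with rational coefficients.
\end{enumerate}
\end{thm}

The construction is effective, which gives

\begin{cor}
\label{cor:undecidable}
From a Turing machine one can compute a birational map of $\bP^k$ over $\Q$ whose entropy is $0$ if the machine halts and $\log2$ if it does not. Hence no algorithm approximates the entropy of such maps, or decides whether it is positive.
\end{cor}

As in Theorem \ref{thm:punchline}, changing the model does not remove the phenomenon.

\begin{thm}
\label{thm:bir}
There are a constant $h_0$ and an integer $k'$ with the following property. Every $\Sigma_2$ number $h\geq h_0$ equals $\hbir(f)$ for some dominant rational self-map $f$ of $\bP^{k'}$ with rational coefficients. The supremum defining $\hbir(f)$ is attained on $(\bP^1)^{k'}$.
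\end{thm}

\subsection{Proof of the main result}
We lift $f$ to a compact space $\X$ on which every rational function is continuous and which has each $\Gamma_X$ as a factor. A point of $\X$ gives every rational function a value in $\bP^1$ and a valuation. The entropy of $f$ on any model is then governed by the ergodic measures on $\X$. There are three steps.

\subsubsection{Imposing equations}
Given a rational map $g$ and finitely many rational functions $M$, we extend $g$ by a few coordinates, one of which serves as an \emph{alarm} (Lemma \ref{lem:alarm}). For each ergodic measure, either all the functions $M$ vanish almost everywhere, or the alarm is $0$ or $\infty$ almost everywhere. The main difficulty is to prevent one violation of the equations from cancelling another. Cancellation needs a tie between two valuations. We show that a recurrent tie would make the rank of a value group exceed the dimension.

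\subsubsection{Running a program}
Valuations of monomials behave like real registers that can be added and compared. With the alarm we force them to run a program, whose steps are supplied by a degenerating H\'enon map. The program makes free choices at a rate $p/q$, and meanwhile checks a condition on $(p,q)$ that takes infinitely long to verify. An irrational rotation forces arbitrarily long checks to occur. The rates that survive produce the infimum in the definition of a $\Sigma_2$ number, and the choice of $(p,q)$ produces the supremum.

\subsubsection{Discarding the other measures}
The remaining ergodic measures can have large entropy on $\X$. For Theorem \ref{thm:main} we choose coordinates on $\bP^k$ in which each of them collapses to a point. For Theorems \ref{thm:punchline}(2) and \ref{thm:bir} we attach the fiber map $z^m+1/(\tau z^m)$. It adds $\log 2m$ to the entropy when $\tau$ stays in a large annulus. When $\tau=\infty$ it adds at most $\log m$, on every model (Proposition \ref{prop:hidden}).

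\subsection{Context and related work}
Guedj \cite[Example 1.4]{Gue05} observed that $(x^d,w+1)$ has zero entropy on $\bP^2$, so that $\htop$ can be smaller than the bound in \eqref{eqn:ds}. The family $g_c$ is a variant of his example. Its entropy is the entropy spectrum of barycenters of invariant measures on the circle, a well studied object \cite{Bou00,FLP08}. Guedj's example regains its entropy on $\bP^1\times\bP^1$. Friedland \cite{Fri07} conjectured that a suitable model always gives equality in \eqref{eqn:ds}, and De Th\'elin \cite{DeT} proposed to study entropy on an infinitely blown up space. The largest dynamical degree of $f_{c,m}$ is $4m$, by the product formula of \cite{DN11}. So Theorem \ref{thm:punchline}(2) is incompatible with Friedland's conjecture, and shows that no countable-valued invariant can replace $\max\lambda_p$ in it.

The loss of entropy in Proposition \ref{prop:hidden} is modeled on the examples of Favre and Rivera-Letelier \cite{FRL10}, in which a non-archimedean rational map has entropy less than the logarithm of its degree. Birkett \cite{Bir24} used the same McMullen maps to build skew products with no algebraically stable model.

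Describing entropies by computability goes back to Hochman and Meyerovitch \cite{HM10}, who treated multidimensional shifts of finite type. The $\Sigma_2$ numbers arise for cellular automata \cite{Hoc09,GZ12} and for computable maps of the Cantor set \cite{GHRS}. The easy implication (1)$\Rightarrow$(2) in Theorem \ref{thm:main} follows the argument of \cite{GHRS}. From these works we also take the idea of emitting free symbols at a rate that a machine verifies.

Our results leave one important case untouched. All our examples preserve fibrations, and their largest dynamical degree occurs at least twice. They therefore say nothing about Guedj's conjecture \cite{Gue05} that equality holds in \eqref{eqn:ds} when it occurs only once. We do not know whether the entropy is rigid for maps with no invariant fibration; see \cite{DLR16} for such maps with equal degrees. We have not tried to minimize $k$, $k'$ or $h_0$.

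\subsection{Organization of the paper}
\begin{itemize}
\item \S\ref{sec:places} introduces $\X$ and bounds the entropy of fibers.
\item \S\ref{sec:continuum} proves Theorem \ref{thm:punchline}.
\item \S\ref{sec:alarm} constructs the alarm.
\item \S\ref{sec:program} describes the program and turns it into a rational map.
\item \S\ref{sec:projective} proves Theorem \ref{thm:main} and Corollary \ref{cor:undecidable}.
\item \S\ref{sec:birational} proves Theorem \ref{thm:bir}.
\end{itemize}

\section{Places, models and relative entropy}
\label{sec:places}

\subsection{The space of places}
Fix a countable field $\kk\subset\C$ over which the maps and the model under discussion are defined. Let $K_n=\kk(x_1,\dots,x_n)$, and let $\Omega_n\subset\C^n$ be the dense set of points whose coordinates are algebraically independent over $\kk$. Evaluation embeds $\Omega_n$ in the compact metrizable space $(\bP^1)^{K_n}$. We denote the closure by $\X_n$. Each $\phi\in K_n$ is a continuous function $\X_n\to\bP^1$, and $\X_1=\bP^1$.

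For $\xi\in\X_n$, the functions that are finite at $\xi$ form a valuation ring containing $\kk$. We write $v=v_\xi$ for its valuation. Thus $\phi(\xi)=0$ means $v(\phi)>0$, and $\phi(\xi)=\infty$ means $v(\phi)<0$. Functions whose valuations are linearly independent over $\Q$ are algebraically independent over $\kk$. Hence
\begin{equation}
\label{eqn:rank}
\dim_\Q v(K_n^*)\otimes\Q\leq n.
\end{equation}
The value group need not be archimedean. For elements $\rho$ and $\rho'\neq0$ of an ordered abelian group, $\st(\rho/\rho')\in[-\infty,\infty]$ denotes the standard part of their ratio. We also write $\rho^-=\max\{0,-\rho\}$.

A dominant rational map $f$ over $\kk$ sends $\Omega_n$ into itself and extends continuously to $\X_n$. We abbreviate $\phi'=\phi\circ f$ and $\phi^{(i)}=\phi\circ f^i$. A statement such as ``$\phi=0$ a.e.'' refers to values on $\X_n$.

The map from $\Omega_n$ to a model $X\subset\bP^N$ extends continuously to $\X_n$: one divides the homogeneous coordinates by one of least valuation. A finite orbit that avoids the indeterminacy set is a limit of orbits from $\Omega_n$. So $\Gamma_X$ is a topological factor of $\X_n$. For an invariant probability measure $\mu$ on $\X_n$, let $h(\mu)$ be its entropy and $h_X(\mu)\leq h(\mu)$ the entropy of its image on $\Gamma_X$. Ergodic measures lift through factor maps, so the variational principle gives
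\begin{equation}
\label{eqn:variational}
\htop(f,X)=\sup_{\mu\text{ ergodic}}h_X(\mu).
\end{equation}

We will use recurrence for an ergodic measure in three forms. A set that almost every orbit visits only finitely often is null. A set that is mapped into itself, up to a null set, has measure $0$ or $1$. A function that is finite a.e.\ returns close to its initial value infinitely often along almost every orbit.

\subsection{Skew products}
Consider a dominant rational map $F(b,z)=(g(b),\varphi_b(z))$ of $\C^n\times\C$, and the factor map $\pi:\X_{n+1}\to\X_n$. Let $\mu$ be an $F$-invariant probability measure and $\nu=\pi_*\mu$. We rely on the relative variational principle of Ledrappier and Walters \cite{LW77}. For any factor map $\pi$ between continuous maps of compact metric spaces, it says that
\begin{equation}
\label{eqn:lw}
\sup_{\pi_*\mu=\nu}h(\mu)=h(\nu)+\int h\bigl(F,\pi^{-1}(\xi)\bigr)\,d\nu(\xi),
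\end{equation}
where the integrand is Bowen's entropy of the fiber.

\begin{prop}
\label{prop:fiber}
If $\varphi\in K_n(z)$ has degree $D$, then $h(\nu)\leq h(\mu)\leq h(\nu)+\log D$.
\end{prop}

\begin{proof}
Fix a finite set $\Psi\subset K_{n+1}$ containing $z$, and an integer $L$. Call the list of values
$$
\bigl(\psi^{(i)}\bigr)_{\psi\in\Psi,\ 0\leq i<L}\ \in\ Z:=(\bP^1)^{L|\Psi|}
$$
the \emph{pattern} of a point. By \eqref{eqn:lw} it suffices to bound, for each $\Psi$ and $\epsilon>0$, the number of points in a fiber $\pi^{-1}(\xi)$ whose patterns differ pairwise by $\epsilon$ in some coordinate.

For $b\in\Omega_n$, the patterns of the points $(b,z)$, $z\in\bP^1$, form a curve $C_b\subset Z$. Its Chow coordinates lie in $K_n$. So the cycle $[C_b]$ converges as $b\to\xi$. Let $C_\xi$ be the support of the limit. Every point of $\pi^{-1}(\xi)$ has its pattern in $C_\xi$.

Give $Z$ the product of Fubini--Study metrics of area one. The area of a curve is then the sum of the degrees of its coordinate projections. Hence $C_\xi$ has area at most $C_\Psi LD^L$. As in \cite{Gro03}, Lelong's inequality shows that a ball of radius $\epsilon/2$ centered on $C_\xi$ contains an area of $C_\xi$ bounded below independently of $L$. So the number of separated patterns is at most $C_\epsilon\operatorname{area}(C_\xi)$, and the fiber has entropy at most $\log D$.
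\end{proof}

The limit cycle may have multiple components, and then the area of its support is smaller. We exploit this for the maps
$$
\Phi_\tau(z)=z^m+\frac{1}{\tau z^m},\qquad m\geq3,
$$
which have degree $2m$.

\begin{prop}
\label{prop:hidden}
Suppose that $\varphi$ is the $r$th iterate of $\Phi_\tau$, where $\tau\in K_n^*$. Suppose also that $\tau=\infty$ and $2|v(\tau')|<3|v(\tau)|$ hold $\nu$-a.e. Then $h(\mu)\leq h(\nu)+r\log m$.
\end{prop}

\begin{proof}
Fix $\xi$ such that the hypotheses hold along its orbit, and keep the notation above. It suffices to show that the projection of $C_\xi$ to the coordinate $(\psi,i)$ has degree at most $C_\Psi(ri+1)^2m^{ri}$. We may assume that $\psi$ depends on $z$.

Choose a sequence $b_j\in\Omega_n$ converging to $\xi$. The degree we want is the number of points of $C_\xi$ at which this coordinate takes a general value $\zeta$. By continuity of proper intersections, each such point is a limit of points of $C_{b_j}$ with the same property. Let $\KK$ be an ultrapower of $\C$ along a nonprincipal ultrafilter on the indices $j$. It is an algebraically closed valued field, whose residue map is the limit along the ultrafilter. Evaluation at $(b_j)$ embeds $K_n$ in $\KK$, and the valuation $v$ of $\KK$ extends $v_\xi$.

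Put $N=ri$ and $\epsilon_l=1/\tau^{(\lfloor l/r\rfloor)}$. The points to be counted are patterns of orbits
$$
z_{l+1}=z_l^m+\epsilon_lz_l^{-m}
$$
in $\KK$, for which $z_N$ is one of at most $\deg_z\psi$ given elements of $\KK^*$. So we fix $z_N$ and count the patterns of its backward orbits.

Write $\rho_l=v(z_l)$ and $e_l=v(\epsilon_l)$, so that $e_l>0$ and $2e_{l+1}<3e_l$. The element $z_l^m$ is a root of $T^2-z_{l+1}T+\epsilon_l$. The Newton polygon gives two cases.
\begin{itemize}
\item If $\rho_{l+1}<e_l/2$, then $m\rho_l$ is $\rho_{l+1}$ or $e_l-\rho_{l+1}$. Each value is taken by $m$ preimages, and $\rho_{l+1}=\min\{m\rho_l,\,e_l-m\rho_l\}$.
\item If $\rho_{l+1}\geq e_l/2$, then all $2m$ preimages have $m\rho_l=e_l/2$.
\end{itemize}
Call $z_l$ \emph{central} if $0\leq\rho_l\leq e_l/m$. In both cases $\rho_{l+1}\geq0$ implies that $z_l$ is central. If $z_l$ is central, then $\rho_l\leq e_l/3<e_{l-1}/2$. So all earlier steps fall under the first case, and all earlier points are central.

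Now consider a rational function of degree $\delta$ over $\KK$. For $v(z)$ between consecutive valuations of its zeros and poles, it is a monomial times a function with residue $1$. Its residue therefore depends only on $v(z)$, unless $v(z)$ is one of at most $4\delta+1$ values. Applying this to the functions in $\Psi$, we obtain at each time $l$ a set of at most $C_\Psi$ \emph{exceptional} valuations. Outside this set, the entries of the pattern at time $l$ depend only on $\rho_l$.

Fix a central point $z_M$. For a backward orbit of $z_M$, let $l$ be the smallest index for which $\rho_l$ is exceptional, or $l=M$ if there is none. The pattern is determined by $z_l$ and $\rho_0,\dots,\rho_{l-1}$. The value of $\rho_l$ determines $\rho_{l+1},\dots,\rho_M$, so there are at most $C_\Psi m^{M-l}$ choices for $z_l$. There are then at most $2^l\leq m^l$ choices for the earlier valuations. Hence the backward orbits of $z_M$ have at most $C_\Psi(M+1)m^M$ patterns.

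Finally, for a backward orbit of $z_N$, let $l$ be the largest index with $\rho_l\geq0$, or $l=0$ if there is none. A point of negative valuation has only $m$ preimages of negative valuation, so there are at most $2m^{N-l}$ choices for $z_l$. If $l>0$, there are at most $2m$ choices for $z_{l-1}$, and this point is central. Summing over $l$ gives at most $4C_\Psi(N+1)^2m^N$ patterns, as required.
\end{proof}

For finite $\tau$ the full degree is visible. Let $\cA(\tau)=\{\frac12|\tau|^{-1/m}\leq|z|\leq2\}$.

\begin{lem}
\label{lem:annulus}
Let $\tau,\tilde\tau\in\C$ satisfy $|\tau|,|\tilde\tau|\geq10^5$ and $|\tilde\tau|\leq2|\tau|$. Every point of $\cA(\tilde\tau)$ has $2m$ distinct preimages under $\Phi_\tau$, all in $\cA(\tau)$. Their mutual distances are bounded below when $\tau$ stays bounded.
\end{lem}

\begin{proof}
If $\zeta\in\cA(\tilde\tau)$, then $|\zeta|\geq\frac12(2|\tau|)^{-1/3}>2|\tau|^{-1/2}$. So the roots of $T^2-\zeta T+1/\tau$ are distinct. They have modulus at most $3$, hence at least $1/(3|\tau|)$. Their $m$th roots lie in $\cA(\tau)$. The last assertion follows by compactness.
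\end{proof}

\section{A continuum of entropies}
\label{sec:continuum}

Let $\cR\subset\C$ be the compact convex set of barycenters $\int x\,d\sigma$ of the probability measures $\sigma$ on the unit circle that are invariant under $x\mapsto x^d$. For $c\in\cR$ put
$$
H(c)=\max\Bigl\{h(\sigma):\int x\,d\sigma=c\Bigr\}.
$$
Since the map is expanding, the maximum exists and $H$ is upper semicontinuous. It is also concave.

\begin{lem}
\label{lem:H}
The interval $[0,1)$ lies in the interior of $\cR$, and $H$ takes every value in $(0,\log d]$ on it.
\end{lem}

\begin{proof}
Haar measure gives $H(0)=\log d$. Only the mass at $1$ has barycenter $1$, so $H(1)=0$. By convexity and the intermediate value theorem, it suffices to show that $0$ is an interior point.

Otherwise some nonzero real linear form $\Lambda$ is non-negative on $\cR$. The roots of $x^{d^j-1}=1$ sum to zero for $j\geq2$. So $\Lambda$ vanishes on the barycenter of every periodic orbit. But the fixed point $1$ has barycenter $1$, and the orbit of $\exp(2\pi i/(d^3-1))$ has non-real barycenter. Indeed this orbit lies in the upper half plane when $d\geq3$, and has sum $(-1+i\sqrt7)/2$ when $d=2$. This is a contradiction.
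\end{proof}

\begin{lem}
\label{lem:cases}
Let $\nu$ be an ergodic measure for $g_c$ on $\X_2$ with $h(\nu)>0$. Then $|x|=1$ a.e., and one of the following holds.
\begin{enumerate}
\item $w$ is finite a.e., $c\in\cR$ and $h(\nu)\leq H(c)$.
\item $w=\infty$ and $v(w')=v(w)$ a.e., and $h(\nu)\leq\log d$.
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition \ref{prop:fiber}, the image $\sigma$ of $\nu$ on $\X_1=\bP^1$ has the same entropy as $\nu$. So $\sigma$ lives on the unit circle. Then $w'-w=x-c$ is finite, and $w$ is either finite a.e.\ or infinite a.e. In the first case the Birkhoff sums of $x-c$ are bounded along a subsequence, by recurrence. Hence $\int x\,d\sigma=c$.
\end{proof}

\begin{lem}
\label{lem:steer}
Let $c$ be an interior point of $\cR$ and $\delta>0$. There is a compact set $\Lambda\subset\{|x|=1\}\times\C$ with $g_c(\Lambda)\subset\Lambda$, on which $g_c$ has entropy at least $H(c)-2\delta$.
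\end{lem}

\begin{proof}
Code the circle by expansions in base $d$. For a word $W$ of length $L$, let $S(W)$ be the $L$th Birkhoff sum of $x-c$ at the point $W000\cdots$. At any point whose expansion begins with $W$, that sum is within $2\pi$ of $S(W)$.

Choose $t>0$ so that the four points $c+ti^j$ lie in $\cR$ and have $H>H(c)-\delta$. Every invariant measure is a limit, weakly and in entropy, of ergodic Markov measures. So for large $L$, the ergodic and Shannon--McMillan theorems give sets $\mathcal W_j$ of at least $e^{L(H(c)-2\delta)}$ words of length $L$ with
$$
|S(W)-Lti^j|+2\pi\leq Lt/5.
$$
Build an infinite word block by block. If $V$ is the part already built, append any word from $\mathcal W_j$, where $i^j$ is chosen within an angle $\pi/4$ of $-S(V)$. This decreases $|S(V)|$ whenever $|S(V)|\geq2Lt$. Hence all Birkhoff sums at the resulting points $x$ are bounded by a constant $R$.

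Let $\Lambda$ be the set of $(x,w)$ with $|x|=1$ and $|w^{(i)}|\leq R$ for all $i\geq0$. It contains $(x,0)$ for all these $x$. So its projection to the circle has entropy at least $H(c)-2\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:punchline}]
In case (2) of Lemma \ref{lem:cases}, almost every point has image $[1:x:w]=[0:0:1]$ in $\bP^2$. So \eqref{eqn:variational} and Lemma \ref{lem:steer} give $\htop(g_c)=H(c)$ for $c\in[0,1)$, and $\htop(g_2)=0$. Conclusion (1) now follows from Lemma \ref{lem:H}.

For Conclusion (2), take $d=2$ and $c\in[0,1)$. We claim that
\begin{equation}
\label{eqn:threefold}
\htop(f_{c,m},X)=H(c)+\log2m
\end{equation}
for every model $X$. This suffices, because the intervals $(\log2m,\log4m]$ with $m\geq3$ cover $(\log6,\infty)$.

Let $\mu$ be ergodic on $\X_3$, with image $\nu$ on $\X_2$. If $h(\nu)\leq H(c)$, Proposition \ref{prop:fiber} gives $h(\mu)\leq H(c)+\log2m$. Otherwise we are in case (2) of Lemma \ref{lem:cases}, and Proposition \ref{prop:hidden} gives $h(\mu)\leq\log2+\log m$. This proves the upper bound in \eqref{eqn:threefold}.

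For the lower bound, let $V\subset\C^3$ be a hypersurface outside which the birational map to $X$ is an open embedding. Let $V_0\subset\C^2$ be a curve outside which $V$ has finite fibers over the $(x,w)$ plane. For small $\delta>0$, Lemma \ref{lem:steer} gives an ergodic measure $\nu$ on $\Lambda$ with $h(\nu)\geq H(c)-3\delta>0$. Its image on the circle has the same entropy, hence no atoms. Translations in $w$ commute with $g_c$, and by Fubini's theorem almost every translate of $\nu$ gives $V_0$ measure zero. After translating we may therefore assume that $\nu(V_0)=0$ and that $|w|\geq10^6$ on $\Lambda$.

Let $\tilde\Lambda$ be the compact set of points over $\Lambda$ with $z^{(i)}\in\cA(w^{(i)})$ for all $i\geq0$. By Lemma \ref{lem:annulus}, every fiber of $\tilde\Lambda\to\Lambda$ is nonempty and has entropy at least $\log2m$. So \eqref{eqn:lw} gives an ergodic measure $\mu$ on $\tilde\Lambda$ over $\nu$ with $h(\mu)\geq h(\nu)+\log2m-\delta$.

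Suppose that $\mu(V)>0$. A typical backward orbit spends a proportion $\mu(V)$ of its time in $V$. Distinct backward orbits over the same backward orbit of $g_c$ differ at all sufficiently early times. Hence at most $\deg V/\mu(V)$ typical ones lie over a typical backward orbit of $g_c$. The natural extension of $\mu$ is then finite over that of $\nu$, and $h(\mu)=h(\nu)$, which is false.

Thus almost every orbit avoids $V$, and $\mu$ is isomorphic to an invariant measure on $\Gamma_X$. Letting $\delta\to0$ proves \eqref{eqn:threefold}.
\end{proof}

\section{Imposing equations on invariant measures}
\label{sec:alarm}

Let $g$ be a dominant rational self-map of $\C^n$, and let $\cM\subset K_n^*$ be a finite set.

\begin{defn}
The \emph{alarm extension} of $g$ for $\cM$ has additional coordinates $\eta_0,\dots,\eta_n,u$. With $\eta=\eta_n$, they evolve by
\begin{gather*}
\eta_0'=2\eta_0,\qquad \eta_j'=\eta_{j-1}\eta_j\quad(1\leq j\leq n),\qquad u'=au,\\
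a=\prod_{M\in\cM}(1+\eta M)(1+\eta^{-1}M)(1+\eta M')(1+\eta^{-1}M').
\end{gather*}
\end{defn}

Each new coordinate is multiplied by a function of the earlier ones. So the extension is birational if $g$ is. It is defined over $\Q$ if $g$ and $\cM$ are.

\begin{lem}
\label{lem:alarm}
Fix an ergodic measure for the alarm extension. Almost everywhere we have $v(\eta)\neq0$, $\st(v(\eta')/v(\eta))=1$ and $a\in\{1,\infty\}$. Moreover, one of the following holds.
\begin{enumerate}
\item[(Q)] The measure is \emph{quiet}: $a=1$ and $M=0$ a.e., for all $M\in\cM$.
\item[(A)] The measure is \emph{alarmed}: $a=\infty$ with positive probability, either $u=0$ a.e.\ or $u=\infty$ a.e., and
\begin{equation}
\label{eqn:dominate}
|v(u)|>\sum_{M\in\cM}v(M)^-\quad\text{a.e.}
\end{equation}
\end{enumerate}
If $1\in\cM$, then \textup{(A)} holds, and any one $|v(\eta_j)|$ may be added to the right side of \eqref{eqn:dominate}.
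\end{lem}

\begin{proof}
A finite nonzero value of $\eta_0$ doubles at each step, so $v(\eta_0)\neq0$ a.e. Also $v(\eta_0')=v(\eta_0)$. Suppose that $v(\eta_{j-1})\neq0$ and $\st(v(\eta_{j-1}')/v(\eta_{j-1}))=1$ a.e. If $\st(v(\eta_j)/v(\eta_{j-1}))$ is finite, it increases by $1$ at each step. So it is infinite a.e., and the same two properties hold for $\eta_j$. By induction, almost everywhere each $|v(\eta_j)|$ is infinitely larger than the preceding one. In particular $v(\eta_0),\dots,v(\eta_n)$ are linearly independent.

We claim that for every $\phi\in K_n^*$,
\begin{equation}
\label{eqn:noties}
v(\phi)\neq\pm v(\eta)\quad\text{a.e.}
\end{equation}
Along an orbit we have
$$
v(\eta^{(i)})=\sum_{l=0}^n\binom il v(\eta_{n-l}).
$$
The polynomials $\binom il$ in $i$ have degrees $0,\dots,n$. So any $n+1$ of the elements $v(\eta^{(i)})$ are linearly independent. On the other hand, all the functions $\phi^{(i)}$ belong to $K_n$. By \eqref{eqn:rank}, the equality $v(\phi^{(i)})=\pm v(\eta^{(i)})$ can hold for at most $n$ values of $i$. Recurrence gives \eqref{eqn:noties}.

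It follows that each factor of $a$ has value $1$ or $\infty$, almost everywhere. If $a=1$ a.e., then $v(M)>|v(\eta)|$ for all $M\in\cM$, and we are in case (Q).

Otherwise $v(u)$ is non-increasing along almost every orbit, and it decreases strictly infinitely often. So the set $\{v(u)=0\}$ is null, and the set $\{v(u)<0\}$ has measure $0$ or $1$. We also have
\begin{equation}
\label{eqn:va}
-v(a)\geq\sum_{M\in\cM}\bigl(v(M)^-+v(M')^-\bigr).
\end{equation}
If $u=0$ a.e., then $v(u)=v(u')-v(a)>-v(a)$, which gives \eqref{eqn:dominate}. If $u=\infty$ a.e., then $-v(u')>-v(a)$. This gives \eqref{eqn:dominate} at the image of almost every point, hence almost everywhere.

If $1\in\cM$, case (Q) is impossible. The factors with $M=1$ add $2|v(\eta)|$ to the right side of \eqref{eqn:va}, and this is at least $|v(\eta_j)|$ and at least $|v(\eta_j')|$. The last assertion follows.
\end{proof}

\section{Programs and rational maps}
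\label{sec:program}

Fix a $\Sigma_2$ number $b=\sup_i\inf_jr(i,j)$ in $[0,1]$ and an integer $\ell\geq2$. Set $\beta=b\log\ell$.

Let $S$ be the set of pairs of integers $(p,q)$ with $0\leq p\leq q$ and $q\geq1$ that satisfy the following condition: either $p=0$, or $p/q\leq r(i,j)$ for all $j$, where $2^i$ is the largest power of $2$ dividing $\gcd(p,q)$. The set $S$ is stable under multiplication by positive odd integers, and
$$
\sup_{(p,q)\in S}p/q=b.
$$
Its complement is computably enumerable. Let $\mathsf n$ be the index of a Turing machine that halts on input $(p,q)$ exactly when $(p,q)\notin S$.

\subsection{The program}
A \emph{program} consists of a finite directed graph with edges $1,\dots,d$ and of registers $\rho_0,\dots,\rho_J$. Each edge $e$ carries
\begin{itemize}
\item finitely many \emph{guards} $L(\rho)>0$ or $L(\rho)=0$, where $L$ is an integer linear form;
\item an \emph{update} $\rho_i\mapsto\rho_i+L_{e,i}(\rho_0,\dots,\rho_{i-1})$, given by integer linear forms with $L_{e,0}=0$;
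\item a \emph{weight} $\omega_e(\gamma)$, an integer polynomial of degree at most one in a variable $\gamma$.
\end{itemize}
A \emph{run} is an infinite path in the graph together with register values in an ordered abelian group. We require that $\rho_0>0$, that the guards of each edge hold before it is taken, and that the values change according to its update. We treat $\rho_0$ as the unit and write $1$ for it.

By Minsky's theorem \cite{Min67} there is a fixed deterministic counter machine $U$ of the following kind. Its non-negative counters $C_1,C_2,\dots$ start at zero. A step changes one counter by $1$, or branches according to whether a counter equals $0$, $\mathsf n$, $p$ or $q$. It halts exactly when the machine with index $\mathsf n$ halts on $(p,q)$.

Our program has the registers $1,P,Q,\alpha,\theta,A,B,I,C_1,C_2,\dots$, in this order. The first four never change. It repeats the following \emph{round}.
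\begin{enumerate}
\item Check that $0<\theta<1$ and that $A$, $B$, $I$ and all counters vanish.
\item In unit steps, raise $I$ until $I=P$, then until $I=Q$; lower it until $I=P$, then until $I=0$. Each step in the first and last of these four loops may use any of $\ell$ parallel edges. We call these steps \emph{free}.
\item While $B<1$, add $1$ to $I$, replace $(A,B)$ by $(A+\theta,B+A+\theta)$, and perform one step of $U$, with $P,Q$ in the role of $p,q$. Leave the loop when $B>1$. No edge leaves the halting state of $U$.
\item While $I>0$, subtract $1$ from $I$ and from every nonzero counter, and replace $(A,B)$ by $(A-\theta,B-A)$. Leave the loop when $I=0$.
\item Replace $\theta$ by $\theta+\alpha-\epsilon$, where $\epsilon\in\{0,1\}$ is such that the result lies strictly between $0$ and $1$.
\end{enumerate}
The two edges in Step (5) have weight $\gamma-\epsilon$. The weight of any other edge is the change it makes in $I$. The numbers $d$ and $J$ do not depend on $b$, since $\mathsf n$ enters only as a coefficient in some guards. The number $J$ does not depend on $\ell$ either.

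In a completed round, $P$ and $Q$ equal integers $0\leq p\leq q$. Step (3) is repeated $j(\theta)$ times, where $j(\theta)$ is the least integer $j$ with $\binom{j+1}2\theta>1$. Step (4) then returns $A$, $B$, $I$ and the counters to zero. The round has total weight $\gamma-\epsilon$. It has $2p$ free steps, and its length is $2q+2j(\theta)+C_0$ for an absolute constant $C_0$.

\subsection{The rational map}
Let $Y(y)=\prod_{e=1}^d(y-e)$. Let $E_e(y)$ be the Lagrange polynomial of degree $d-1$ that is $1$ at $e$ and $0$ at the other roots of $Y$. For a linear form $L=\sum l_i\rho_i$, write $x^L=\prod x_i^{l_i}$. Define a map $g$ in the variables $s,y,\check y,\gamma,w,x_0,\dots,x_J$ by
\begin{gather*}
s'=s,\qquad y'=\frac{Y(y)}s+\check y,\qquad\check y'=y,\qquad\gamma'=\gamma,\\
w'=w+\Delta,\quad\text{where }\Delta=\sum_eE_e(y)\,\omega_e(\gamma),\\
x_i'=x_i\sum_eE_e(y)\,x^{L_{e,i}}.
\end{gather*}
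This is a birational map over $\Q$. In \S\ref{sec:birational} we use instead the non-invertible variant $g^\flat$, in which $\check y$ is omitted and $y'=Y(y)/s$. The rest of this section applies to both.

Let $\cM$ consist of those of the following functions that are not identically zero:
\begin{itemize}
\item $s$, $x_0$, $Y(y)$ and $2\gamma^2-1$;
\item $E_e(y)E_{\tilde e}(y')$, whenever $\tilde e$ does not start at the endpoint of $e$;
\item $E_e(y)\,x^L$ for each guard $L>0$ of $e$, and $E_e(y)(x^L-1)$ for each guard $L=0$ of $e$;
\item $E_e(y)\bigl(x_i'/(x_ix^{L_{e,i}})-1\bigr)$, for all $e$ and $i$.
\end{itemize}
Suppose that all these functions vanish along the orbit of a point $\xi$. Then the values $e_i=y^{(i)}(\xi)$ form a path in the graph, which we call the \emph{itinerary} of $\xi$. The valuations $v(x_0^{(i)}),\dots,v(x_J^{(i)})$ make this path a run. Moreover $\gamma=\pm1/\sqrt2$ at $\xi$, and $\Delta^{(i)}$ has the value $\omega_{e_i}(\gamma)$.

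\begin{prop}
\label{prop:upper}
Let $\nu$ be an ergodic measure for $g$ or $g^\flat$. Suppose that almost everywhere $w$ is finite and all functions in $\cM$ vanish. Then the itinerary, as a stationary process, has entropy at most $\beta$.
\end{prop}

\begin{proof}
A run that completes only finitely many rounds eventually stays in one loop. The weights there are all $+1$ or all $-1$, so $w$ tends to infinity. By recurrence this has probability zero. Hence the set $G$ of points at Step (1) has positive measure, and almost every run completes infinitely many rounds. The invariant quantities $p$, $q$, $\gamma$ and $\bar\alpha=\st(\alpha/1)$ are constant a.e.

Start at a typical point of $G$, and let $\epsilon_1,\epsilon_2,\dots$ be the successive choices in Step (5). After $t$ rounds, $w$ has changed by $t\gamma-\sum_{i\leq t}\epsilon_i$. This is bounded along a subsequence, by recurrence for the first return map to $G$. The quantity $t\bar\alpha-\sum_{i\leq t}\epsilon_i$ is bounded because $0<\theta<1$. So $\bar\alpha=\gamma$ is irrational.

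The standard part of $\theta$ therefore takes arbitrarily small values, and $j(\theta)$ is unbounded. Thus $U$ runs for arbitrarily many steps without halting. We conclude that $(p,q)\in S$, and so $p/q\leq b$.

It remains to count the itineraries of length $T$ of typical points of $G$. If we ignore the choices among parallel edges, such an itinerary is determined by the signs of
$$
\theta+i\alpha-i'\quad\text{and}\quad\tbinom{j+1}2(\theta+i\alpha-i')-1,\qquad0\leq i,i',j\leq T+1.
$$
These are $O(T^3)$ integer linear forms in three variables. A system of signs that is realized in an ordered abelian group is also realized in $\Q$, by Fourier--Motzkin elimination. So the number of systems of signs is polynomial in $T$. There are at most $(p/q)T+2p$ free steps. Hence $G$ is covered, up to a null set, by $T^{O(1)}e^{\beta T}$ cylinders of length $T$. The Shannon--McMillan theorem concludes the proof.
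\end{proof}

Let $\hat g$ and $\hat g^\flat$ be the alarm extensions of $g$ and $g^\flat$ for $\cM$. We now construct many orbits for them.

Fix $(p,q)\in S$. Run the program over $\R$ with $P=p$, $Q=q$, $\alpha=\gamma=1/\sqrt2$ and a Lebesgue typical initial value $\theta_0\in(0,1)$. No guard blocks this run, since $U$ never halts and a typical $\theta_0$ gives no ties. The register values do not depend on the choices made at free steps. Since $j(\theta)\leq1+\sqrt{2/\theta}$ is integrable, the ergodic theorem gives two facts.
\begin{enumerate}
\item[(F1)] Free steps have frequency $2p/(2q+C_1)$, where $C_1$ is an absolute constant.
\item[(F2)] The upper frequency of the times with $I>R$ tends to $0$ as $R\to\infty$.
\end{enumerate}
Replacing $(p,q)$ by large odd multiples, we see that the frequencies in (F1) have supremum $b$.

\begin{prop}
\label{prop:lower}
Fix such a run $e_0,e_1,\dots$, with any choice of free edges, and fix $w_0\in\C$ and $T\geq1$. There are points with coordinates algebraically independent over $\kk$ whose orbits under $\hat g$, or $\hat g^\flat$, have the following property. At each time $i\leq T$, the values of $y$, $w$, $u$ and $\eta$ are as close as we like to
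$$
e_i,\qquad w_0+I+\theta-\theta_0,\qquad1,\qquad\text{and a nonzero number depending only on $i$},
$$
respectively. Here $I$ and $\theta$ are the register values at time $i$.
\end{prop}

\begin{proof}
The orbits of $(y,\check y)$ are the solutions of $Y(y_i)=s(y_{i+1}-y_{i-1})$. For $g^\flat$ the term $y_{i-1}$ is absent. Impose these equations for $0\leq i\leq T+2$, with $y_{-1}=y_{T+3}=0$. The roots of $Y$ are simple, so for small $s$ the implicit function theorem gives a solution with $y_i\to e_i$ as $s\to0$.

Start with $\gamma=1/\sqrt2$, $w=w_0$, $u=\eta_j=1$ and $x_j=t^{\rho_j}$. Here $0<t<1$, and $\rho_j$ are the initial register values. Let $s\to0$ with $t$ fixed. At each time $i\leq T+1$, the coordinate $x_j$ tends to $t$ raised to the current value of $\rho_j$. The coordinate $w$ tends to $w_0$ plus the total weight so far, which is $I+\theta-\theta_0$. Every function in $\cM$ tends to $0$ or to a positive power of $t$.

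So if we take $t$ small and then $s$ small, all functions in $\cM$ are as small as we like up to time $T+1$. The numbers $\eta^{(i)}$ are fixed powers of $2$. Hence $a$ and $u$ stay as close as we like to $1$. The map is regular along this finite orbit, so we may perturb the initial point to make its coordinates algebraically independent.
\end{proof}

\section{Entropy on projective space}
\label{sec:projective}

We keep the notation of \S\ref{sec:program} and put $\kappa=u/(1+u^2)$. Let $\mathcal F$ consist of the coordinates of $\hat g$ and the two functions $y\kappa$, $w\kappa$. Let $f$ be the alarm extension of $\hat g$ for the set
$$
\{1\}\cup\{\phi,\phi^{-1}:\phi\in\mathcal F\}.
$$
We denote its new coordinates by $\tilde\eta_j$ and $\tilde u$. Let $\phi_1,\phi_2,\dots$ be all the coordinates of $f$ other than $y$, $w$ and $\tilde u$. They include $u$. Consider the map
\begin{equation}
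\label{eqn:coords}
\bigl[\,1:y\kappa:w\kappa:\tilde u\phi_1:\tilde u\phi_2:\cdots:\tilde u^2u\,\bigr]
\end{equation}
to $X=\bP^k$, where $k$ is the number of coordinates of $f$. It is birational: we recover first $\tilde u=\tilde u^2u/\tilde uu$, then the $\phi_j$, and then $y$ and $w$. In this way $f$ becomes a birational self-map of $\bP^k$ over $\Q$. The integer $k$ does not depend on $b$ or $\ell$.

\begin{prop}
\label{prop:exact}
This map has entropy $\htop(f,\bP^k)=\beta$.
\end{prop}

\begin{proof}
We begin with the lower bound. Take the orbits of Proposition \ref{prop:lower} with $w_0=0$, so that $\kappa$ is close to $1/2$. Choose the $\tilde\eta_j$ and $\tilde u$ generically, with $\tilde u$ very small. Up to time $T$, the point \eqref{eqn:coords} is then as close as we like to $[2:y:w:0:\cdots:0]$. At a free step, $|w|\leq q+2$. So different choices of free edges give orbits that are separated by a distance independent of $T$. By (F1), the entropy is at least $\frac{2p}{2q+C_1}\log\ell$ for every $(p,q)\in S$. Hence it is at least $\beta$.

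For the upper bound, let $\mu$ be an ergodic measure on $\X_k$. By \eqref{eqn:variational} we must show that $h_X(\mu)\leq\beta$. The last assertion of Lemma \ref{lem:alarm} applies to the second extension. It shows that $\tilde u=0$ a.e.\ or $\tilde u=\infty$ a.e., and that
$$
|v(\tilde u)|>|v(\tilde\eta_j)|+\sum_{\phi\in\mathcal F}|v(\phi)|\quad\text{a.e., for each }j.
$$
If $\tilde u=\infty$, the last entry of \eqref{eqn:coords} has smaller valuation than all the others. Almost every point then has the same image in $X$, and $h_X(\mu)=0$.

So suppose that $\tilde u=0$. All entries of \eqref{eqn:coords} after the third vanish, and the image in $X$ is determined by
$$
\Pi=[1:y\kappa:w\kappa]=[\kappa^{-1}:y:w]\in\bP^2.
$$
We apply Lemma \ref{lem:alarm} to the first extension $\hat g$, and distinguish three cases. Put $\chi=w\kappa$, so that
\begin{equation}
\label{eqn:chi}
\chi'=(\chi+\Delta\kappa)\,\kappa'/\kappa.
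\end{equation}
In the quiet cases $\Delta$ is finite. So $w$ is then either finite a.e.\ or infinite a.e.

\medskip
\emph{Case 1: the measure is quiet and $w$ is finite.} Since $a=1$, the value of $u$ is invariant. So $u$ and $\kappa$ are constant a.e., and $\Pi$ is a function of the values of $y$ and $w$. The value of $w$ moves by translations that are determined by the itinerary. Such an isometric extension does not increase entropy. Proposition \ref{prop:upper} gives $h_X(\mu)\leq\beta$.

\medskip
\emph{Case 2: the measure is quiet and $w=\infty$.} Here $y$ is finite, so $\Pi=[\chi^{-1}:0:1]$. The value of $u$ is again constant. If it is neither $0$ nor $\infty$, then $\kappa\neq0$ and $\chi=\infty$. Otherwise both $\kappa'/\kappa$ and $w'/w$ have value $1$, so the value of $\chi$ is invariant. Either way $\Pi$ is constant a.e., and $h_X(\mu)=0$.

\medskip
\emph{Case 3: the measure is alarmed.} The set $\cM$ contains $Y(y)$ and $2\gamma^2-1$. So \eqref{eqn:dominate} gives
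$$
v(\kappa)=|v(u)|>d\,v(y)^-+2v(\gamma)^-.
$$
Hence $y\kappa$ and $\Delta\kappa$ vanish, and $\Pi$ is determined by the value of $\chi$.

If $u=\infty$ a.e., then $\kappa'/\kappa$ has the value of $1/a$. This is always $1$ or $0$, and it is $0$ infinitely often along almost every orbit. By \eqref{eqn:chi}, a finite value of $\chi$ stays fixed until it becomes $0$, and then remains $0$. If $u=0$ a.e., then $\kappa'/\kappa$ has the value of $a$. In the same way, a nonzero value of $\chi$ eventually becomes $\infty$ and remains so. In both situations, ergodicity shows that $\chi=0$ a.e.\ or $\chi=\infty$ a.e. Once more $h_X(\mu)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (3) implies (1). Given a $\Sigma_2$ number $h\geq0$, choose $\ell\geq2$ with $\log\ell\geq h$ and apply Proposition \ref{prop:exact} with $b=h/\log\ell$. This shows that (2) implies (3).

Now assume (1). Choose a computable sequence of finite open covers $\mathcal U_i$ of $\bP^n$, by semialgebraic sets defined over $\Q$, with mesh tending to zero. The projection of $\Gamma_{\bP^n}$ to the first $j$ factors is the closure of the graph of $(f,\dots,f^{j-1})$. It is semialgebraic and defined over the real algebraic numbers. Let $N(i,j)$ be the least number of products of members of $\mathcal U_i$ needed to cover it. By Tarski's decision procedure, $N(i,j)$ is computable. It is submultiplicative in $j$, so
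$$
\htop(f)=\sup_i\lim_{j\to\infty}\frac{\log N(i,j)}j=\sup_i\inf_{j\geq1}\frac{\log N(i,j)}j.
$$
Replacing each quotient by a computable rational upper bound within $1/j$ of it proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:undecidable}]
Let $r(i,j)$ be $0$ if the given machine halts within $j$ steps, and $1$ otherwise. Take $\ell=2$. The index $\mathsf n$, and hence the map $f$, can be computed from the machine.
\end{proof}

\section{Entropy on all models}
\label{sec:birational}

We now take $\ell=2$, so that $d$ is an absolute constant, and we use the variant $\hat g^\flat$. List its coordinates as $s,y,\gamma,w,x_0,\dots,x_J,\eta_0,\dots,\eta,u$. The image of each coordinate depends only on that coordinate and the earlier ones. It has degree one in that coordinate, except for $y'$, which has degree $d$. So by Proposition \ref{prop:fiber}, an invariant measure $\nu$ for $\hat g^\flat$ has the same entropy as its image in the $(s,y)$ variables, and $h(\nu)\leq\log d$.

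\begin{lem}
\label{lem:coding}
If $\nu$ is ergodic and quiet, and $w$ is finite a.e., then $h(\nu)\leq\beta$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:upper}, it suffices to show that a point $\xi\in\X_2$ with $s=0$ and $y^{(i)}=e_i\in\{1,\dots,d\}$ for all $i$ is determined by the sequence $(e_i)$. We have
$$
y-e_0=\frac{s\,y'}{\prod_{e\neq e_0}(y-e)},
$$
and similarly at later times. By induction we obtain a series $\hat y\in\Q[[s]]$, depending only on $(e_i)$, whose truncations $\hat y_N$ satisfy $v(y-\hat y_N)\geq Nv(s)$.

Let $G\in\kk[s,y]$. If $G(s,\hat y)$ has a nonzero leading term $\lambda s^j$, then $G/s^j$ has value $\lambda$ at $\xi$. If $G(s,\hat y)=0$, then $G/s^j$ has value $0$ for every $j$. Two coprime polynomials cannot both vanish on $\hat y$. So the value at $\xi$ of every element of $\kk(s,y)$ is determined by $\hat y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bir}]
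Fix $r$ with $2^r\geq d$, and put $h_0=2r\log6r$. For $m\geq3r$, consecutive values of $2r\log2m$ differ by less than $\log2$. So any $\Sigma_2$ number $h\geq h_0$ can be written
$$
h=\beta+2r\log2m,\qquad\beta=b\log2,
$$
where $m\geq3$ and $b\in[0,1]$ is a $\Sigma_2$ number. Take the map $\hat g^\flat$ for this $b$. Define $f$ by adding two coordinates $z_1,z_2$, with
$$
z_j'=\Phi_{\tau_j}^r(z_j),\qquad\tau_1=10^6+(\eta+\eta^{-1})\frac{u-1}{u+1},\qquad\tau_2=w.
$$
This is a dominant rational map over $\Q$, in a number $k'$ of variables that does not depend on $h$.

Given a model, choose $\kk$ so that the model is defined over it. Let $\mu$ be an ergodic measure on $\X_{k'}$, and let $\nu$ be its image for $\hat g^\flat$. If $\nu$ is quiet and $w$ is finite, then Lemma \ref{lem:coding} and Proposition \ref{prop:fiber} give $h(\mu)\leq\beta+2r\log2m$.

If $\nu$ is quiet and $w=\infty$, then $v(\tau_2')=v(\tau_2)<0$. If $\nu$ is alarmed, then $(u-1)/(u+1)$ has value $\pm1$. In that case $v(\tau_1)=-|v(\eta)|$, and Lemma \ref{lem:alarm} gives $\st(v(\tau_1')/v(\tau_1))=1$. In both cases Proposition \ref{prop:hidden} applies to one of the two new coordinates, and Proposition \ref{prop:fiber} applies to the other. Hence
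$$
h(\mu)\leq\log d+r\log m+r\log2m\leq2r\log2m.
$$
By \eqref{eqn:variational}, we have $\hbir(f)\leq h$.

We finish by bounding the entropy on $(\bP^1)^{k'}$ from below. Fix $(p,q)\in S$ and $R>0$. Take the orbits of length $T$ given by Proposition \ref{prop:lower} with $w_0=10^6$, one for each choice of free edges. They are separated by the coordinate $y$. Along each of them, $\tau_1$ is close to $10^6$ and $\tau_2$ is within $2$ of $10^6+I$. So Lemma \ref{lem:annulus} applies at every step.

Over each such orbit, choose $z_j\in\cA(\tau_j)$ at time $T$ and pull back. At a time with $I\leq R$, allow all $(2m)^{2r}$ preimages of $(z_1,z_2)$. At any other time, select a single preimage. At the last time at which two of the resulting orbits differ, they are distinct preimages of one point, and $I\leq R$. By Lemma \ref{lem:annulus} and compactness, their distance then exceeds a positive constant that does not depend on $T$.

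Now let $T\to\infty$ and then $R\to\infty$. By (F1) and (F2),
$$
\htop\bigl(f,(\bP^1)^{k'}\bigr)\geq\frac{2p}{2q+C_1}\log2+2r\log2m.
$$
The supremum of the right side over $(p,q)\in S$ is $h$.
\end{proof}

\end{document}
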